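\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{{\bf Theorem}}[section]
\newtheorem{proposition}[theorem]{{\bf Proposition}}
\newtheorem{lemma}[theorem]{{\bf Lemma}}
\newtheorem{definition}[theorem]{{\bf Definition}}
\newtheorem{remark}[theorem]{{\bf Remark}}
\numberwithin{equation}{section}

\renewcommand{\H}{\mathsf{H}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\CC}{\mathcal{C}}

\begin{document}

\title[Non-Schottky free groups in hyperbolic 4-space]
{Convex cocompact free groups with wild limit sets in hyperbolic 4-space}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study convex cocompact representations of the free group $F_k$ into the isometry group of $\H^4$, the hyperbolic $4$-space, by means of right-angled necklaces of balls. In $\H^3$ all such representations are Schottky. Our main result is that this fails in $\H^4$: for every $k\ge 13$ there are convex cocompact representations of $F_k$ whose limit sets are wild Cantor sets. They give infinitely many topological types of hyperbolic $4$-manifolds, hence infinitely many components of the space of convex cocompact representations, and these components accumulate at a boundary point of the Schottky locus. We also show that every closed hyperbolic $4$-manifold group has free subgroups of this kind. Finally, a convex cocompact free group whose limit set has Hausdorff dimension at most $1$ is Schottky, and the constant $1$ is optimal.
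\end{abstract}

\maketitle

\section{\bf Introduction}

Free Kleinian groups and handlebodies are closely tied together in dimension three. M\"obius transformations which pair $2k$ disjoint discs on the Riemann sphere generate a Schottky group. It is free of rank $k$, its limit set is a Cantor set, and it uniformizes a handlebody. By a theorem of Maskit \cite{maskit}, every convex cocompact free subgroup of $\Isom^+(\H^3)$ is of this form. The convex cocompact representations of the free group $F_k$ therefore make up one connected open set. By the density theorem \cite{namazi-souto,ohshika}, its closure contains every discrete faithful representation.

Much less is known about representations into $\Isom^+(\H^4)$. Tan, Wong and Zhang \cite{twz} developed the trigonometry of right-angled hexagons in $\H^4$ as a first step towards the character varieties of free groups and surface groups. For recent work on coordinates, see Gongopadhyay, Kalane and Mukherjee \cite{gkm}. A basic question about these varieties is to describe the convex cocompact locus. For closed surface groups, Gromov, Lawson and Thurston \cite{glt} found components other than the quasi-Fuchsian one, which are detected by an Euler number or by the knotting of the limit circle. A free group has no second homology and its limit set is a Cantor set. So neither invariant is available, and one may ask whether Maskit's theorem remains true.

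Recall that a subgroup of $\Isom^+(\H^4)$ is a {\it Schottky group} if it has generators $g_1,\dots,g_k$ for which there are disjoint, smoothly embedded closed balls $D_1,D_1',\dots,D_k,D_k'$ in $\Sp^3=\partial\H^4$ such that $g_i$ maps the interior of $D_i$ onto the complement of $D_i'$. The balls need not be round. A Cantor set in $\Sp^3$ is {\it tame} if a homeomorphism of $\Sp^3$ moves it into a round circle, and {\it wild} otherwise.

Freedman and Skora \cite{freedman-skora} constructed non-conformal actions of free groups on $\Sp^3$ with wild Cantor limit sets. Bestvina and Cooper \cite{bestvina-cooper} then found a discrete conformal group with a wild Cantor limit set (see also Matsumoto \cite{matsumoto}). Their group contains parabolic elements. We refer to Kapovich \cite[\S 7]{kapovich} for a survey of groups with totally disconnected limit sets. To our knowledge, no convex cocompact example has been given before.

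Let $\CC_k\subset{\rm Hom}(F_k,\Isom^+(\H^4))$ be the open set of faithful representations with convex cocompact image. Our main result is the following.

\begin{theorem}[Non-Schottky free groups in $\H^4$]\label{thm:intro-main}
For every $k\ge 13$ there is a sequence $\rho_1,\rho_2,\dots$ in $\CC_k$ with the following properties.
\begin{itemize}
\item[(i)] The limit set of each $\rho_n(F_k)$ is a wild Cantor set, and $\rho_n(F_k)$ is not a Schottky group.
\item[(ii)] The manifolds $\H^4/\rho_n(F_k)$ are pairwise non-homeomorphic, and none is homeomorphic to the interior of a handlebody.
\item[(iii)] The sequence $\rho_n$ converges to a representation which is also a limit of Schottky representations.
\end{itemize}
\end{theorem}

\begin{remark}{\rm
The topological type of the quotient is locally constant on $\CC_k$. Hence $\CC_k$ has infinitely many components, even modulo conjugation and ${\rm Aut}(F_k)$, and Schottky representations are not dense among discrete faithful ones. For $k=13$ the conformal boundaries of our examples are aspherical, and no $2$-sphere in the domain of discontinuity separates the limit set.}
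\end{remark}

Such groups are present in every closed hyperbolic $4$-manifold.

\begin{theorem}\label{thm:intro-lattice}
Every cocompact lattice in $\Isom^+(\H^4)$ contains a convex cocompact free subgroup whose limit set is a wild Cantor set.
\end{theorem}

Kleinian groups with small limit sets have been studied by Liu and Wang \cite{liu-wang} and by Hou \cite{hou}. Hou obtains classical Schottky groups below a bound on the Hausdorff dimension which depends on the rank. For Schottky groups in the sense above we can determine the exact threshold.

\begin{theorem}\label{thm:intro-dim}
A convex cocompact free subgroup of $\Isom^+(\H^4)$ whose limit set has Hausdorff dimension at most $1$ is a Schottky group. For every $\varepsilon>0$ there is a convex cocompact free subgroup whose limit set is a wild Cantor set of Hausdorff dimension less than $1+\varepsilon$.
\end{theorem}

The idea behind the examples is simple. The group generated by inversions in a closed chain of balls is virtually a surface group, and knotting the chain knots the limit circle, as in \cite{glt}. We use instead an infinite chain which is invariant under a loxodromic element $x$ and runs from one fixed point of $x$ to the other. Together with $x$, the inversions now generate a virtually {\it free} group. The chain projects to a knot of winding number one in $\Sp^1\times\Sp^2$. Such a knot can be non-trivial, as in Mazur's construction \cite{mazur}, and the chain is then a wild arc of Fox--Artin type \cite{fox-artin}. Periodic arcs of this type were used by Apanasov and Tetenov \cite{apanasov-tetenov} to produce wild limit $2$-spheres.

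The difficulty in Theorem \ref{thm:intro-main} is that the rank grows with the number of balls, so infinitely many knots must be made from a fixed number of them. We take a doubly periodic chain-link fence with twelve balls per period and roll it up in infinitely many ways. This uses J{\o}rgensen's cyclic groups which converge geometrically to a rank two lattice (see \cite{jorgensen-marden}). Such limits also lie behind the bumping of components discovered by Anderson and Canary \cite{anderson-canary}.

We do not know whether non-Schottky groups exist in ranks $2\le k\le 12$, which include the rank two case that motivated \cite{twz}. Our method also says nothing about $\H^n$ for $n\ge5$, where the chains can be unknotted.

The paper is arranged as follows. In \S\ref{s:free} we collect what we need about convex cocompact free groups. In \S\ref{s:necklace} we introduce right-angled necklaces and compute their conformal boundaries. The fence is constructed in \S\ref{s:fence}. In \S\ref{s:main} we prove Theorems \ref{thm:intro-main} and \ref{thm:intro-lattice}, and in \S\ref{s:dim} we prove Theorem \ref{thm:intro-dim}. The appendix (\S\ref{s:appendix}) contains a comparison of Hausdorff dimensions which is used only in \S\ref{s:dim}.

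\section{\bf Convex cocompact free groups in $\H^4$}\label{s:free}

\subsection{Convex cocompact groups}

We use the upper half-space model, so that $\Sp^3=\R^3\cup\{\infty\}$. A discrete group $\Gamma$ of isometries of $\H^4$ has a limit set $\Lambda\subset\Sp^3$ and a domain of discontinuity $\Omega=\Sp^3\setminus\Lambda$. It is {\it convex cocompact} if $(\H^4\cup\Omega)/\Gamma$ is compact. If $\Gamma$ is also torsion-free, we write
$$ X(\Gamma)=(\H^4\cup\Omega)/\Gamma, \qquad Y(\Gamma)=\partial X(\Gamma)=\Omega/\Gamma. $$

We use the following standard facts; see \cite{bowditch} and \cite{kapovich}. The manifold $X(\Gamma)$ is diffeomorphic to a compact neighborhood of the convex core with smooth, strictly convex boundary. Conversely, a compact hyperbolic $4$-manifold with strictly convex boundary has faithful, convex cocompact holonomy, and it is diffeomorphic to the corresponding $X(\Gamma)$. The limit set is homeomorphic to the Gromov boundary of $\Gamma$.

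In particular, if $\Gamma$ is free of rank $k\ge2$, then $\Lambda$ is a Cantor set, $\Omega$ is connected, and there is an exact sequence
\begin{equation}\label{eq:exact}
1\longrightarrow\pi_1(\Omega)\longrightarrow\pi_1(Y(\Gamma))\longrightarrow\Gamma\longrightarrow1.
\end{equation}

\subsection{A criterion for Schottky groups}

\begin{proposition}\label{prop:criterion}
For a convex cocompact free group $\Gamma<\Isom^+(\H^4)$ of rank $k\ge2$, the following are equivalent:
\begin{itemize}
\item[(a)] $\Gamma$ is a Schottky group;
\item[(b)] $\Omega$ is simply connected;
\item[(c)] $\pi_1(Y(\Gamma))$ is free of rank $k$.
\end{itemize}
If these conditions fail, then $\Lambda$ is a wild Cantor set.
\end{proposition}

\begin{proof}
Assume (a), and let $P$ be the complement of the interiors of the paired balls. The translates of $P$ are punctured $3$-spheres, glued along $2$-spheres in the pattern of a tree. Their union is an open subset of $\Omega$ with compact quotient, so it is all of $\Omega$. This gives (b). Conditions (b) and (c) are equivalent by (\ref{eq:exact}), since $F_k$ is Hopfian.

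Assume (b) and (c). By the prime decomposition and the Poincar\'e conjecture \cite{morgan-tian}, $Y(\Gamma)$ is a connected sum of $k$ copies of $\Sp^1\times\Sp^2$. Cut it along $k$ spheres to obtain a simply connected piece, and lift this piece to $P\subset\Omega$. By Alexander's theorem, each of the $2k$ boundary spheres of $P$ bounds a ball on the side away from $P$. The deck transformations which pair the spheres generate $\Gamma$ and pair these balls. This gives (a).

The last assertion holds because a tame Cantor set has simply connected complement.
\end{proof}

\subsection{Stability under perturbation}

Fix a free basis of $F_k$ and a left-invariant Riemannian distance $d$ on $\Isom^+(\H^4)$. The following notion is due to Bowen \cite{bowen}.

\begin{definition}{\rm
A {\it virtual $\varepsilon$-perturbation} of $\rho\in\CC_k$ consists of a subgroup $F'<F_k$ of finite index and a map $\psi:F_k\to\Isom^+(\H^4)$ such that
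$$ \psi(f'f)=\psi(f')\psi(f), \qquad d\big(\psi(fs),\psi(f)\rho(s)\big)\le\varepsilon $$
for all $f'\in F'$, all $f\in F_k$, and all basis elements and their inverses $s$.}
\end{definition}

\begin{lemma}\label{lem:stable}
For each $\rho\in\CC_k$ there is $\varepsilon>0$ such that, for every virtual $\varepsilon$-perturbation $(F',\psi)$ of $\rho$, the representation $\psi|_{F'}$ is faithful and convex cocompact, and $X(\psi(F'))$ is diffeomorphic to $X(\rho(F'))$.
\end{lemma}

\begin{proof}
Let $C\subset\H^4$ be the preimage of a compact neighborhood of the convex core with smooth, strictly convex boundary. Let $C_0\subset C$ be a compact set whose translates cover $C$. Choose a smooth, compactly supported function $u\ge0$ on $\H^4$ which is positive on $C_0$. Working in the hyperboloid model, let $D(p)$, for $p\in C$, be the point of $\H^4$ proportional to
$$ \sum_{f\in F_k}u\big(\rho(f)^{-1}p\big)\,\psi(f)\rho(f)^{-1}p. $$
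Then $D\circ\rho(f')=\psi(f')\circ D$ for $f'\in F'$.

For $f_0\in F_k$, the map $\psi(f_0)^{-1}\circ D\circ\rho(f_0)$ is given by the same formula, with $\psi(f)\rho(f)^{-1}$ replaced by $\psi(f_0)^{-1}\psi(f_0f)\rho(f)^{-1}$. Near $C_0$ only a fixed finite set of $f$ contributes. For these $f$, the latter isometries tend to the identity as $\varepsilon\to0$, uniformly in $f_0$ and $\psi$. So for small $\varepsilon$ the map $D$ is everywhere locally $C^2$-close to an isometry. It is therefore the developing map of a hyperbolic structure on $C/\rho(F')$ with strictly convex boundary and holonomy $\psi|_{F'}$.
\end{proof}

Taking $F'=F_k$, we see that $\CC_k$ is open and that the diffeomorphism type of $X$ is locally constant on it. By Proposition \ref{prop:criterion}, the Schottky representations form a union of components of $\CC_k$.

\subsection{Simplicial volume}\label{ss:volume}

We write $\|Y\|$ for the simplicial volume of a compact orientable $3$-manifold whose boundary is empty or a union of tori. It is a homotopy invariant of closed manifolds, and it is additive under connected sums and under gluing along incompressible tori. It vanishes on Seifert manifolds, and it is proportional to the volume on hyperbolic ones \cite{gromov,soma}.

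If two compact manifolds have homeomorphic interiors, then their boundaries are $h$-cobordant, and so homotopy equivalent. Thus $\pi_1(Y(\Gamma))$ and $\|Y(\Gamma)\|$ are topological invariants of the open manifold $\H^4/\Gamma$.

\section{\bf Right-angled necklaces}\label{s:necklace}

\subsection{Necklaces and their knots}

Let $x$ be an orientation-preserving similarity of $\R^3$ with ratio different from $1$, and let $o$ be its fixed point. Put
$$ V_x=(\R^3\setminus\{o\})/\langle x\rangle\cong\Sp^1\times\Sp^2. $$

\begin{definition}{\rm
A {\it right-angled chain} is a sequence $(B_j)_{j\in\Z}$ of closed round balls in $\R^3$ such that $\partial B_j$ and $\partial B_{j+1}$ meet orthogonally, and $B_i\cap B_j=\emptyset$ for $|i-j|\ge2$. Let $N\ge4$ be even. A {\it necklace of length $N$} for $x$ is a right-angled chain in $\R^3\setminus\{o\}$ with $x(B_j)=B_{j+N}$ for all $j$.}
\end{definition}

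The polygonal line through the centers of the balls projects to a knot $K\subset V_x$, which we call the {\it knot of the necklace}. It has winding number one, that is, it represents a generator of $\pi_1(V_x)$.

The flat discs spanning the circles $\partial B_j\cap\partial B_{j+1}$ cut the union of the balls into convex pieces, each crossed by an unknotted arc of the polygonal line. So this union projects to a regular neighborhood of $K$. Let $E\subset V_x$ be the complement of its interior, and let $\widetilde E\subset\R^3\setminus\{o\}$ be the preimage of $E$. The torus $\partial E$ is a union of $N$ annuli $A_j$, where $A_j$ comes from $\partial B_j$. The core of each $A_j$ is a meridian of $K$.

\subsection{The group of a necklace}

Consider the abstract group
\begin{equation}\label{eq:GN}
G_N=\big\langle\, x,\ r_j\ (j\in\Z)\ \big|\ r_j^2=(r_jr_{j+1})^2=1,\ \ xr_jx^{-1}=r_{j+N}\,\big\rangle.
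\end{equation}
It is the semidirect product of the right-angled Coxeter group $W=\langle r_j:j\in\Z\rangle$ with $\langle x\rangle$. Define a homomorphism $G_N\to(\Z/2)^2$ by sending $x$ to $0$, and $r_j$ to $(1,0)$ or $(0,1)$ according as $j$ is even or odd. Let $\Gamma_N$ be its kernel.

\begin{lemma}\label{lem:rank}
The group $\Gamma_N$ is free of rank $N+1$.
\end{lemma}

\begin{proof}
By (\ref{eq:GN}), $G_N$ is the fundamental group of a circular graph of finite groups. It has $N$ vertex groups $\langle r_j,r_{j+1}\rangle\cong(\Z/2)^2$ and $N$ edge groups $\langle r_j\rangle$. The vertex groups map isomorphically onto $(\Z/2)^2$. Hence $\Gamma_N$ acts freely on the Bass--Serre tree, and the quotient graph has $N$ vertices and $2N$ edges.
\end{proof}

A necklace of length $N$ defines a representation of $G_N$, in which $r_j$ acts as the inversion in $\partial B_j$. The elements of $\Gamma_N$ preserve orientation.

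\begin{proposition}\label{prop:group}
The representation of $G_N$ defined by a necklace is faithful and convex cocompact. Its domain of discontinuity is the union of the $W$-translates of $\widetilde E$, and $\widetilde E$ is a strict fundamental domain for $W$.
\end{proposition}

\begin{proof}
Let $\Pi\subset\H^4$ be the closed region outside the hemispheres over the balls $B_j$. These hemispheres form a locally finite family, they meet at most two at a time, and they meet at right angles. By Poincar\'e's polyhedron theorem \cite{ratcliffe}, $W$ acts faithfully and discretely, with strict fundamental domain $\Pi$. The element $x$ preserves $\Pi$, so $G_N$ also acts faithfully and discretely.

The same description of the hemispheres holds near each point of $\widetilde E$, as there are no tangencies. Hence the union $U$ of the $W$-translates of $\Pi\cup\widetilde E$ is open in $\H^4\cup\Sp^3$, and $G_N$ acts properly on it. Thus $U\subset\H^4\cup\Omega$. The quotient $U/G_N=(\Pi\cup\widetilde E)/\langle x\rangle$ is compact, so $U$ is closed in $\H^4\cup\Omega$. As $U$ contains $\H^4$, we have $U=\H^4\cup\Omega$.
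\end{proof}

\subsection{The conformal boundary of a necklace}

\begin{proposition}\label{prop:boundary}
Let $\Gamma$ be the image of $\Gamma_N$ under the representation defined by a necklace, and let $E$ be the exterior of the knot of the necklace.
\begin{itemize}
\item[(a)] If $E$ is a solid torus, then $\Gamma$ is a Schottky group.
\item[(b)] Otherwise $Y(\Gamma)$ is aspherical, its fundamental group contains $\Z^2$, and $\|Y(\Gamma)\|=4\|E\|$. In particular, the limit set of $\Gamma$ is a wild Cantor set.
\end{itemize}
\end{proposition}

\begin{proof}
By Proposition \ref{prop:group}, $Y(\Gamma)$ is made of four copies of $E$, indexed by $(\Z/2)^2$. Two copies are glued by the identity along $A_j$ when their indices differ by the image of $r_j$.

Write a collar of $\partial E$ as $Q\times\Sp^1$, where $\Sp^1$ is the meridian of $K$. Here $Q$ is an annulus, one of whose boundary circles is a polygon with $N$ sides, and $A_j$ is the product of the $j$-th side with $\Sp^1$. The four copies of $Q$ glue up to a connected surface $\Sigma$ with four boundary circles. In this gluing, $4N$ sides become $2N$ edges and $4N$ corners become $N$ vertices, so $\chi(\Sigma)=-N$. Hence
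\begin{equation}\label{eq:Y}
Y(\Gamma)=(\Sigma\times\Sp^1)\cup(\text{four copies of }E),
\end{equation}
where the fiber $\Sp^1$ is glued to the meridian of $K$ in each copy.

The sphere $\{{\rm pt}\}\times\Sp^2$ meets $K$ algebraically once, so the meridian of $K$ is null-homologous in $E$. If $E$ is a solid torus, this meridian therefore bounds a disc in $E$. Then (\ref{eq:Y}) gives $\pi_1(Y(\Gamma))\cong\pi_1(\Sigma)$, which is free of rank $N+1$. Now (a) follows from Proposition \ref{prop:criterion}.

For (b), note first that $E$ is irreducible. Indeed, a sphere in $E$ must separate $V_x$, because $K$ has non-zero intersection number with every non-separating sphere. So it bounds a ball in $V_x$, and this ball cannot contain $K$. Since $E$ is not a solid torus, $\partial E$ is incompressible. Thus (\ref{eq:Y}) is a union of aspherical pieces along incompressible tori. The assertions follow from \S\ref{ss:volume} and Proposition \ref{prop:criterion}.
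\end{proof}

In case (b) we have $H_2(\Omega)=0$ and $\pi_2(\Omega)=\pi_2(Y(\Gamma))=0$ only in the second, homotopical, sense: $H_2(\Omega)$ is non-zero by Alexander duality, but no non-zero class in it is spherical. Hence no $2$-sphere in $\Omega$ separates the limit set.

\begin{remark}{\rm
The wildness can also be seen directly. Folding along the spheres retracts $\Omega$ onto $\widetilde E$. So $\pi_1(\Omega)$ contains $\pi_1(\widetilde E)$, the kernel of the winding number map $\pi_1(E)\to\Z$. This kernel is trivial only when $E$ is a solid torus.}
\end{remark}

\section{\bf A chain-link fence of balls}\label{s:fence}

\subsection{The fence}

Write points of $\R^3=\C\times\R$ as $(w,t)$. We also use the coordinates
$$ s={\rm Re}\,w\in\R,\qquad P={\rm Im}\,w+it\in\C. $$
Put $\tau=\pi+i$, and let the lattice $L=2\pi\Z+\tau\Z$ act by translations in $w$. Let $h_0$ be the helix $P=e^{is}$. Its $L$-translates are the helices
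$$ h_m:\quad P=m+(-1)^me^{is},\qquad m\in\Z. $$
At each value of $s$, any two of them are at distance at least $1$. The stabilizer of each $h_m$ in $L$ is $2\pi\Z$. Neighboring helices wind around each other like the wires of a chain-link fence.

Let $c_j$ be the point of $h_0$ with $s=(2j+1)\pi/12$. Let $B_j$ be the ball with center $c_j$ and radius $r$, where
$$ 2r^2=|c_j-c_{j+1}|^2=(\pi/6)^2+4\sin^2(\pi/12)=0.542\dots $$
Then $\partial B_j$ and $\partial B_{j+1}$ are orthogonal, and $B_{j+12}=B_j+2\pi$. The {\it fence} is the family of all $L$-translates of these balls. Its centers are the points of the helices $h_m$ at which $s$ is an odd multiple of $\pi/12$.

\begin{lemma}\label{lem:fence}
Two balls of the fence which are not consecutive on the same helix are disjoint.
\end{lemma}

\begin{proof}
Since $(2r)^2<1.085$, it suffices to show that the squared distance between the centers exceeds $1.09$. We may assume that they lie on $h_0$ and $h_m$, at $s=\varphi$ and $s=\varphi'$. Then $u=|\varphi-\varphi'|/2$ is a multiple of $\pi/12$, and the squared distance is
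\begin{equation}\label{eq:dist}
4u^2+\big|e^{i\varphi}-(-1)^me^{i\varphi'}-m\big|^2.
\end{equation}
If $u\ge\pi/6$, the first term is at least $\pi^2/9>1.09$. So let $u\le\pi/12$, which forces $m\ne0$.

If $m$ is even, the second term is at least $(2-2\sin(\pi/12))^2>2$.

If $m$ is odd and $u=0$, the second term is
$$ m^2+4-4m\cos\varphi\ \ge\ 5-4\cos(\pi/12)\ >\ 1.13. $$

If $m$ is odd and $u=\pi/12$, then $|e^{i\varphi}+e^{i\varphi'}|=2\cos(\pi/12)=1.931\dots$, which differs from $|m|$ by more than $0.93$. So (\ref{eq:dist}) exceeds $0.27+0.86$.
\end{proof}

The polygonal line through the $c_j$ is a graph over the $s$-axis. At each $s$ it is within $(\pi/6)^2/8<0.04$ of $h_0$. Hence it is isotopic to $h_0$, and the isotopy remains embedded in $(\C/L)\times\R$.

\subsection{The complement of the fence}

Let $M$ be the complement in $(\C/L)\times\R$ of the image of $h_0$. It has three torus ends.

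\begin{lemma}\label{lem:hyperbolic}
The manifold $M$ has a complete hyperbolic metric of finite volume.
\end{lemma}

\begin{proof}
The sublattice $2\pi\Z+2i\Z$ has index two in $L$. The corresponding double cover $M'$ of $M$ fibers over the circle $s\in\R/2\pi\Z$. Its fiber is the annulus $\C/2\Z$, with coordinate $P$, punctured at the two moving points $e^{is}$ and $1-e^{is}$.

The involution $P\mapsto1-P$ interchanges these two points. The quotient of the annulus is a plane, with two branch points coming from $P=\pm\frac12$. Removing them gives a thrice-punctured sphere $S$, in which the moving point traces a loop $\gamma$.

We claim that $\gamma$ is neither trivial nor peripheral. Consider the covering $\C\setminus(\frac12+\Z)\to S$. The loop $\gamma$ lifts to the unit circle, which winds once around each of $\pm\frac12$. So $\gamma$ is not trivial, and it is not a power of a loop around one branch point. It is not a non-zero power of the loop around the third puncture either, because the deck transformation of that loop is a translation by $\pm2$.

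It follows that $\gamma$ fills $S$. By Kra's theorem \cite{kra}, pushing a point along $\gamma$ is a pseudo-Anosov class of the four-punctured sphere. By the Euler--Poincar\'e formula, its invariant foliations have one prong at each puncture. They therefore lift to foliations which are regular at $P=\pm\frac12$, and the monodromy of $M'$ is pseudo-Anosov. By Thurston's hyperbolization theorem \cite{thurston}, $M'$ is hyperbolic, and hence so is $M$.
\end{proof}

Let $E_n$ be the manifold obtained from $M$ by Dehn filling both ends $t\to\pm\infty$ along the slope $2\pi n+\tau\in L$, and truncating the third end. By Thurston's Dehn filling theorem \cite{thurston}, the interior of $E_n$ is hyperbolic for large $n$, and
\begin{equation}\label{eq:volumes}
\vol(E_n)<\vol(M),\qquad \lim_{n\to\infty}\vol(E_n)=\vol(M).
\end{equation}

\subsection{Rolling up the fence}\label{ss:roll}

For $\lambda\in\C$ with ${\rm Re}\,\lambda\ne0$ and for $v\in\C$, define
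$$ f_\lambda^v(w,t)=\Big(e^{\lambda v}w+\frac{e^{\lambda v}-1}{\lambda},\ |e^{\lambda v}|\,t\Big),
\qquad \Psi_\lambda(w,t)=f_\lambda^w(0,t). $$
The maps $f_\lambda^v$ are similarities with the common fixed point $o=(-1/\lambda,0)$, and $f_\lambda^vf_\lambda^{v'}=f_\lambda^{v+v'}$. Put $x_\lambda=f_\lambda^{2\pi}$. As $\lambda\to0$, the map $x_\lambda$ tends to the translation by $2\pi$, and $\Psi_\lambda$ tends to the identity in the $C^1$ topology on compact sets.

The map $\Psi_\lambda$ is a covering of the complement of the vertical line through $o$. Its deck group consists of the translations by $(2\pi i/\lambda)\Z$, and it satisfies $\Psi_\lambda(w+v,t)=f_\lambda^v\Psi_\lambda(w,t)$. So it identifies
$$ (\C/L_\lambda)\times\R,\qquad L_\lambda=2\pi\Z+(2\pi i/\lambda)\Z, $$
with the complement of two circles in $V_{x_\lambda}$. Adding these circles is Dehn filling along the slope $2\pi i/\lambda$ at both ends.

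We use two sequences of parameters,
$$ \lambda_n=\frac{2\pi i}{2\pi n+\tau},\qquad \mu_n=\frac{\pi}{n}. $$
Both tend to $0$. We have $L_{\lambda_n}=L$ and $L_{\mu_n}=2\pi\Z+2ni\Z\subset L$.

For small $\lambda$, define balls $B_j(\lambda)$ as follows. Put $B_j(\lambda)=B_j$ for $0\le j\le10$. Let $B_{11}(\lambda)$ be a ball of radius $r$ which is orthogonal to $B_{10}$ and to $x_\lambda(B_0)$, and which tends to $B_{11}$ as $\lambda\to0$. Such a ball exists: its center is constrained to lie on two spheres, and at $\lambda=0$ these spheres meet transversally at $c_{11}$, because $c_{10},c_{11},c_{12}$ are not collinear. Finally, put $B_{j+12}(\lambda)=x_\lambda(B_j(\lambda))$.

\begin{proposition}\label{prop:roll}
For large $n$ and $\lambda\in\{\lambda_n,\mu_n\}$, the balls $B_j(\lambda)$ form a necklace of length $12$ for $x_\lambda$. The exterior of its knot is $E_n$ if $\lambda=\lambda_n$, and it is a solid torus if $\lambda=\mu_n$.
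\end{proposition}

\begin{proof}
Consecutive balls are orthogonal by construction. Lift $B_0(\lambda),\dots,B_{11}(\lambda)$ by the branch of $\Psi_\lambda^{-1}$ which is close to the identity. The lifts converge to $B_0,\dots,B_{11}$ as $\lambda\to0$. The preimages of all the $B_j(\lambda)$ are the $L_\lambda$-translates of these twelve sets. Since $L_\lambda\subset L$, they are uniformly close to balls of the fence.

By Lemma \ref{lem:fence} and periodicity, two of these preimages can meet only if they correspond to consecutive balls on one helix. Translation by a non-zero multiple of $2\pi i/\lambda$ moves each helix to a different one. Therefore $B_i(\lambda)$ and $B_j(\lambda)$ are disjoint for $|i-j|\ge2$.

The same comparison shows that the knot of the necklace is isotopic to the image of $\Psi_\lambda(h_0)$ in $V_{x_\lambda}$. For $\lambda=\lambda_n$, its exterior is $E_n$ by definition. For $\lambda=\mu_n$, which is real, we have along $h_0$
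$$ |\Psi_\lambda(w,t)-o|^2=e^{2\lambda s}(\lambda^{-2}+\sin^2s). $$
The logarithmic derivative of this function of $s$ is at least $2\lambda-\lambda^2>0$. So the curve meets each sphere centered at $o$ exactly once, and transversally. Its exterior is an orientable disc bundle over the circle, that is, a solid torus.
\end{proof}

\section{\bf Non-Schottky components of the convex cocompact locus}\label{s:main}

\subsection{Infinitely many components at one cusp}

We now prove Theorem \ref{thm:intro-main}, in the following more precise form.

\begin{theorem}\label{thm:main}
Let $k\ge13$. For large $n$ there are representations $\rho_n,\sigma_n\in\CC_k$ such that:
\begin{itemize}
\item[(a)] $\sigma_n(F_k)$ is a Schottky group;
\item[(b)] the fundamental group of $Y(\rho_n(F_k))$ contains $\Z^2$, and $\|Y(\rho_n(F_k))\|=4\|E_n\|$;
\item[(c)] the sequences $\rho_n$ and $\sigma_n$ converge to the same representation.
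\end{itemize}
For $k=13$ the manifolds $Y(\rho_n(F_k))$ are aspherical.
\end{theorem}

\begin{proof}
First let $k=13$, and identify $F_{13}$ with $\Gamma_{12}$ by Lemma \ref{lem:rank}. Let $\rho_n$ and $\sigma_n$ be the representations defined by the necklaces of Proposition \ref{prop:roll}, with $\lambda=\lambda_n$ and $\lambda=\mu_n$ respectively. They lie in $\CC_{13}$ by Proposition \ref{prop:group}. For large $n$ the manifold $E_n$ is hyperbolic, so it is not a solid torus. Thus (a), (b) and asphericity follow from Proposition \ref{prop:boundary}.

The group $G_{12}$ is generated by $x,r_0,\dots,r_{11}$. As $\lambda\to0$, their images converge to the translation by $2\pi$ and to the inversions in $\partial B_0,\dots,\partial B_{11}$. This proves (c).

Now let $k>13$. Choose a small closed round ball $D\subset\R^3$ which is disjoint from the fence and from its own non-trivial $L$-translates. Arguing as in the proof of Proposition \ref{prop:roll}, we see that for large $n$ the ball $D$ projects injectively into the interior of the exterior of each of the two knots. So $D$ is disjoint from its images under all non-trivial elements of $\rho_n(F_{13})$ and of $\sigma_n(F_{13})$.

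Fix $k-13$ M\"obius transformations which pair $2(k-13)$ disjoint round balls in the interior of $D$. Use them to extend $\rho_n$ and $\sigma_n$ to $F_k=F_{13}*F_{k-13}$. By the Klein combination theorem, the extensions lie in $\CC_k$, and each conformal boundary changes by connected sum with $k-13$ copies of $\Sp^1\times\Sp^2$. By Proposition \ref{prop:criterion} and \S\ref{ss:volume}, properties (a) and (b) persist. So does (c), since the new generators do not depend on $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro-main}]
By (\ref{eq:volumes}), we may pass to a subsequence along which $\|E_n\|$ is strictly increasing. By Theorem \ref{thm:main}(b), the fundamental group of $Y(\rho_n(F_k))$ is not free, so (i) follows from Proposition \ref{prop:criterion}. The boundary of a handlebody has free fundamental group, so (ii) follows from \S\ref{ss:volume}. Assertion (iii) follows from Theorem \ref{thm:main}(a) and (c).
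\end{proof}

\subsection{Subgroups of cocompact lattices}

We use the following result of Bowen \cite{bowen}. If $\Delta$ is a cocompact lattice in $\Isom^+(\H^4)$ and $\rho\in\CC_k$, then for every $\varepsilon>0$ there is a virtual $\varepsilon$-perturbation $(F',\psi)$ of $\rho$ such that $\psi(F')$ lies in a conjugate of $\Delta$.

\begin{proof}[Proof of Theorem \ref{thm:intro-lattice}]
Apply Bowen's theorem to one of the representations $\rho_n\in\CC_{13}$, with $\varepsilon$ given by Lemma \ref{lem:stable}. Then $\psi(F')$ is free and convex cocompact, and $Y(\psi(F'))$ is diffeomorphic to a finite cover of $Y(\rho_n(F_{13}))$. So its fundamental group contains $\Z^2$. By Proposition \ref{prop:criterion}, the limit set of $\psi(F')$ is wild.
\end{proof}

\section{\bf The Hausdorff dimension of wild limit sets}\label{s:dim}

The two halves of Theorem \ref{thm:intro-dim} are Propositions \ref{prop:small} and \ref{prop:thin} below. In the second, one takes any knot whose exterior is not a solid torus, for instance one with exterior $E_n$, and applies Proposition \ref{prop:boundary}(b).

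\subsection{Limit sets of dimension at most one}

\begin{proposition}\label{prop:small}
If $\Gamma<\Isom^+(\H^4)$ is convex cocompact and free of rank at least two, and $\dim_H\Lambda\le1$, then $\Gamma$ is a Schottky group.
\end{proposition}

\begin{proof}
We may assume that $\infty\notin\Lambda$. By Sullivan \cite{sullivan}, $\Lambda$ has finite Hausdorff measure in its dimension. So it has finite length.

We claim that $\Lambda$ is purely unrectifiable. Otherwise it meets some $C^1$ arc in a set of positive length. Let $\xi$ be a density point of this set in the arc, and let $a_n$ be the dilation by the factor $n$ centered at $\xi$. Fix $z\in\H^4$ vertically above $\xi$. The points $a_n^{-1}z$ run down a geodesic towards $\xi$, so they stay a bounded distance from $\Gamma z$. Hence there are $g_n\in\Gamma$ such that a subsequence of $a_ng_n$ converges to a M\"obius transformation $a$. Along it, $a_n\Lambda=a_ng_n\Lambda$ converges to $a\Lambda$. By the choice of $\xi$, this limit contains the tangent line of the arc. This is impossible, as $\Lambda$ is a Cantor set.

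By the Besicovitch--Federer theorem \cite[Theorem 18.1]{mattila}, the orthogonal projection of $\Lambda$ to almost every line has measure zero. Choose three linearly independent such lines. The planes perpendicular to each of them which miss $\Lambda$ are dense. Therefore $\Lambda$ is covered by finitely many disjoint closed parallelepipeds of arbitrarily small diameter, each meeting $\Lambda$. A given loop in $\Omega$ avoids these when they are small enough, and it contracts in their complement. So $\Omega$ is simply connected, and Proposition \ref{prop:criterion} applies.
\end{proof}

\subsection{Thin necklaces}

For a right-angled chain with centers $p_j$ and radii $\varrho_j$, put
$$ c_{ij}=\frac{|p_i-p_j|^2-\varrho_i^2-\varrho_j^2}{2\varrho_i\varrho_j}. $$
Two balls are orthogonal when $c_{ij}=0$, and disjoint when $c_{ij}>1$. The {\it straight chain} consists of the unit balls centered at the points $(\sqrt2\,j,0,0)$. It has $c_{ij}=(i-j)^2-1$. In Proposition \ref{prop:compare} of the appendix we show that if $0<\alpha<1$ and a necklace satisfies
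\begin{equation}\label{eq:compare}
2c_{ij}-2\ \ge\ \big(2(i-j)^2-4\big)^\alpha\qquad\text{whenever }|i-j|\ge2,
\end{equation}
then its limit set has Hausdorff dimension at most $1/\alpha$.

\begin{proposition}\label{prop:thin}
Let $K$ be any knot of winding number one in $\Sp^1\times\Sp^2$, and let $0<\alpha<1$. For all large even $N$ there is a necklace of length $N$ with knot $K$ whose limit set has Hausdorff dimension at most $1/\alpha$.
\end{proposition}

\begin{proof}
Take $x(p)=2p$, and represent $K$ by a smooth curve in $V_x$. Lift it to $\gamma:\R\to\R^3\setminus\{0\}$, with unit speed in the metric $|dp|/|p|$ and with $\gamma(t+\ell)=2\gamma(t)$. Put
$$ \Delta(t,t')=\frac{|\gamma(t)-\gamma(t')|}{\sqrt{|\gamma(t)|\,|\gamma(t')|}}. $$
This function is unchanged when both variables are shifted by $\ell$. The ratio $\Delta(t,t')/|t-t'|$ tends uniformly to $1$ as $t-t'\to0$. Also, $\Delta(t,t')$ is positive for $t\ne t'$ and grows exponentially with $|t-t'|$. Hence $\Delta(t,t')\ge\kappa|t-t'|$ for some $\kappa>0$.

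For small $\eta>0$, attach to each $t$ the ball with center $\gamma(t)$ and radius $\eta|\gamma(t)|$. Put $t_0=0$, and let $t_{j+1}$ be the first $t>t_j$ whose ball is orthogonal to that of $t_j$. By the implicit function theorem, $t_{j+1}$ depends continuously on $t_j$ and $\eta$, and
$$ t_{j+1}-t_j=(\sqrt2+o(1))\,\eta $$
uniformly as $\eta\to0$. For each large $N$, the intermediate value theorem gives an $\eta$ with $t_N=\ell$, and $\eta\to0$ as $N\to\infty$. Extend the sequence by $t_{j+N}=t_j+\ell$.

Using $|p|^2+|q|^2\le|p-q|^2+2|p||q|$, we obtain
$$ c_{ij}\ \ge\ \frac{1-\eta^2}{2\eta^2}\,\Delta(t_i,t_j)^2-1. $$
Put $m=|i-j|$. For large $N$ this gives $c_{ij}\ge\frac12\kappa^2m^2-1$ for all $m$. So (\ref{eq:compare}) holds for $m\ge m_0$, where $m_0$ does not depend on $N$. For $2\le m<m_0$ it gives $2c_{ij}-2\ge2m^2-4-o(1)$ as $N\to\infty$. Since $2m^2-4\ge4$, the inequality (\ref{eq:compare}) holds for these $m$ too when $N$ is large.

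In particular $c_{ij}>1$ for $|i-j|\ge2$, so the balls form a necklace. Its knot is a fine polygon inscribed in $K$, and so is isotopic to $K$. Now apply Proposition \ref{prop:compare}.
\end{proof}

\section{\bf Appendix: Comparing a necklace with the straight chain}\label{s:appendix}

\subsection{Distances to the walls}

Consider a right-angled chain and its reflection group $W$. Let $\mathfrak h_j$ be the hemisphere over $B_j$. The hyperplanes $w\mathfrak h_j$, for $w\in W$, are called {\it walls}. They correspond to the reflections of $W$, so the walls of any two chains are naturally in bijection. Fix a point $z\in\H^4$ outside all the $\mathfrak h_j$, and put
$$ b_j=\sinh d(z,\mathfrak h_j),\qquad y_{ij}=2c_{ij}-2\quad(|i-j|\ge2). $$

\begin{lemma}\label{lem:positive}
For each wall $\mathfrak h$, the number $\sinh d(z,\mathfrak h)$ is given by a polynomial in the $y_{ij}$ and the $b_j$ which has non-negative integer coefficients, is linear and homogeneous in the $b_j$, and does not depend on the chain or on $z$.
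\end{lemma}

\begin{proof}
In the hyperboloid model, let $e_j$ be the unit normal of $\mathfrak h_j$ with $\langle z,e_j\rangle=b_j$. Then $\langle e_i,e_j\rangle=-c_{ij}$. Put $f_j(w)=\langle z,we_j\rangle$, so that $|f_j(w)|=\sinh d(z,w\mathfrak h_j)$. We have
$$ f_j(wr_p)=\begin{cases}-f_p(w)&\text{if } j=p,\\ f_j(w)&\text{if }|j-p|=1,\\ f_j(w)+(2+y_{jp})f_p(w)&\text{if }|j-p|\ge2.\end{cases} $$
Thus $f_j(w)$ is a universal integer polynomial, linear and homogeneous in the $b_i$. Call a polynomial {\it positive} if its coefficients are non-negative.

Let $I(w)$ be the set of $i$ for which $wr_i$ is shorter than $w$. The corresponding generators commute with each other, and for $p\notin I(w)$ we have
$$ I(wr_p)=\{p\}\cup\{i\in I(w):|i-p|=1\}. $$
We show by induction on the length of $w$ that $-f_i(w)$ is positive for $i\in I(w)$, and that
$$ g_j(w)=f_j(w)+\sum_{i\in I(w),\ |i-j|\ge2}f_i(w) $$
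is positive for $j\notin I(w)$. It follows that $f_j(w)$ is positive for $j\notin I(w)$, which proves the lemma.

The case $w=1$ is clear. Let $w'=wr_p$ with $p\notin I(w)$. The first assertion for $w'$ is immediate from the recursion. For the second, let $j\notin I(w')$. Below, $R$ denotes a sum of terms $-f_i(w)$ with $i\in I(w)$, which is positive. There are three cases.
\begin{itemize}
\item If $|j-p|=1$, then $j\notin I(w)$, and $g_j(w')=g_j(w)+R$.
\item If $|j-p|\ge2$ and $j\notin I(w)$, then $g_j(w')=g_j(w)+(1+y_{jp})f_p(w)+R$.
\item If $|j-p|\ge2$ and $j\in I(w)$, then every $i\in I(w')$ other than $p$ satisfies $|i-j|=1$. Hence
$$ g_j(w')=f_j(w)+(1+y_{jp})f_p(w)=g_p(w)+y_{jp}f_p(w)+R. $$
\end{itemize}
In each case $g_j(w')$ is positive.
\end{proof}

\subsection{The dimension estimate}

\begin{proposition}\label{prop:compare}
If $0<\alpha<1$ and a necklace satisfies {\rm(\ref{eq:compare})}, then its limit set has Hausdorff dimension at most $1/\alpha$.
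\end{proposition}

\begin{proof}
We mark the data of the straight chain by a superscript $0$, and take $z^0$ in the vertical plane $\H^2$ over the line of centers. The walls of the straight chain meet this plane orthogonally, in geodesics. The reflections and the translation by $\sqrt2$ generate a Fuchsian group which permutes these geodesics transitively. The stabilizer of each geodesic acts cocompactly on it. Hence the number of walls within distance $T$ of $z^0$ is $O(e^T)$, and
\begin{equation}\label{eq:series}
\sum_{\mathfrak h}\big(\sinh d(z^0,\mathfrak h^0)\big)^{-\sigma}<\infty\qquad\text{for }\sigma>1.
\end{equation}

By hypothesis, $y_{ij}\ge(y_{ij}^0)^\alpha$. The numbers $b_j^0$ grow quadratically in $|j|$, whereas the $b_j$ grow exponentially, since $\mathfrak h_{j+N}=x\mathfrak h_j$. So $b_j\ge\kappa(b_j^0)^\alpha$ for some $\kappa>0$ and all $j$. Now apply Lemma \ref{lem:positive}. The polynomial is a sum of monomials with coefficient $1$, allowing repetitions, and $t\mapsto t^\alpha$ is subadditive. Therefore
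$$ \sinh d(z,\mathfrak h)\ \ge\ \kappa\big(\sinh d(z^0,\mathfrak h^0)\big)^\alpha $$
for every wall $\mathfrak h$. By (\ref{eq:series}), the series $\sum_{\mathfrak h}e^{-\sigma d(z,\mathfrak h)}$ converges for $\sigma>1/\alpha$.

Seen from $z$, the round ball in $\Sp^3$ which lies beyond a wall $\mathfrak h$ has diameter $O(e^{-d(z,\mathfrak h)})$. If the ray from $z$ to a point $\xi$ crosses only finitely many walls, then $\xi$ lies in a $W$-translate of $\widetilde E\cup\{o,\infty\}$. Since $\widetilde E\subset\Omega$, all but countably many limit points lie in infinitely many of these balls. Hence the $\sigma$-dimensional Hausdorff measure of the limit set is zero for every $\sigma>1/\alpha$.
\end{proof}

\end{document}
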